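\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\def\w{\omega}
\def\p{\partial}
\def\RR{\mathbb{R}}
\def\An{\mathcal{A}}
\def\Lin{\mathcal{L}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{Non-existence of the inviscid limit for the unforced 2D Navier--Stokes equations with a fixed, almost log-Lipschitz datum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that vanishing viscosity does not select a solution of the 2D incompressible Euler equations. We construct a compactly supported stationary Euler flow $u_0$, smooth outside one point and with vorticity in $L^p$ for every $p<\infty$, such that the solutions of the unforced Navier--Stokes equations with datum $u_0$ have no limit as $\nu\to0$. Along one sequence of viscosities they converge to $u_0$, and along another they converge to an Euler flow that starts to move at once. The gradient of $u_0$ can be taken of size $|\log|x||^{1+\epsilon}$, and we find the exact threshold. The proof uses a hierarchy of vorticity layers, as in the blow-up construction of C\'ordoba and Mart\'inez-Zoroa, with the cascade running from the small scales to the large ones.
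\end{abstract}

\section{Introduction}

We study the incompressible Navier--Stokes equations on $\RR^2$,
\begin{equation}\label{NS}
\p_tu^\nu+u^\nu\cdot\nabla u^\nu+\nabla p^\nu=\nu\Delta u^\nu,\qquad \nabla\cdot u^\nu=0,\qquad u^\nu(\cdot,0)=u_0,
\end{equation}
with no force, no boundary, and a datum $u_0\in L^2$ that does not depend on $\nu$. For each $\nu>0$ there is a unique global solution. For $\nu=0$ we obtain the Euler equations.

It has long been hoped that, when the Euler equations have several solutions, the physical one is singled out by letting $\nu\to0$, as happens for scalar conservation laws. The basic question behind this \emph{selection principle} is whether $\lim_{\nu\to0}u^\nu$ exists.

If the vorticity $\w_0=\curl u_0$ is in $L^1\cap L^\infty$, it does: the Euler solution is unique by the theorem of Yudovich \cite{Y1}, and $u^\nu$ converges to it \cite{Chemin}. Uniqueness extends to some mildly unbounded vorticities \cite{Y2}. If $\w_0\in L^1\cap L^p$ with $1<p<\infty$, DiPerna and Majda \cite{DM} proved that subsequences of $u^\nu$ converge to Euler solutions. To our knowledge, it has remained open whether the whole family converges. Selection does hold for some rough data with symmetry. Bardos, Titi and Wiedemann \cite{BTW} proved it for shear flows, including some for which the Euler equations have infinitely many admissible solutions.

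The known negative results concern linear equations or use a force. Colombo, Crippa and Sorella \cite{CCS}, and Huysmans and Titi \cite{HT}, showed that vanishing diffusivity does not select a solution of the transport equation with a prescribed rough velocity. For the 3D Navier--Stokes equations with rough forces that depend on $\nu$, in the framework of \cite{BD}, distinct inviscid limits were obtained by Bru\`e, Colombo, Crippa, De Lellis and Sorella \cite{BCCDS} and by Cheskidov \cite{Ches}. In shell models, the dependence of the limit on the sequence of viscosities was observed by Mailybaev \cite{Mail}.

In the plane, Vishik \cite{Vishik} proved non-uniqueness for the Euler equations with $L^p$ vorticity and a singular force (see also \cite{book,CFMS}). Albritton, Colombo and Mescolini \cite{ACM} studied the inviscid limit in that forced setting, and reached the non-unique solutions by perturbing the datum by an amount that depends on $\nu$. Bru\`e, Colombo and Kumar \cite{BCK} obtained unforced non-uniqueness for $p$ close to $1$ by convex integration. Non-uniqueness for the Euler equations does not by itself answer the question. For a radial vorticity, for example, \eqref{NS} reduces to the heat equation, and the limit exists no matter how many Euler solutions there are.

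The purpose of this paper is to answer the question in the negative. The structure of the construction resembles that in the work of C\'ordoba and Mart\'inez-Zoroa \cite{CM} on blow-up for the forced 3D Euler equations. They use infinitely many vorticity layers at widely separated scales. Each layer has almost no self-interaction and acts on the next one through a single term in the expansion of its velocity. The resulting growth is exponential, and the times needed by the successive layers are summable. This method has since led to singularities with smooth forces and with no force, see for instance \cite{ABC,Zheng}. Our cascade runs in the opposite direction, so that an event at the viscous scale reaches scale one in a time that does not depend on $\nu$. That errors might travel upscale in this way was proposed by Lorenz \cite{Lorenz}. Inverse cascades of a different kind have been constructed at fixed viscosity, see \cite{CP,CDP}.

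\subsection{The main result}

Let $\Theta:[0,\infty)\to[1,\infty)$ be continuous and non-decreasing. We denote by $X_\Theta$ the set of compactly supported stationary solutions $u_0$ of the Euler equations that are smooth outside the origin, belong to $W^{1,p}(\RR^2)$ for all $p<\infty$, and satisfy for some constant $C$
$$|\nabla u_0(x)|\le C\,\Theta\big(\log^+(1/|x|)\big).$$

\begin{theorem}\label{main}
\emph{(i)} If $\int_0^\infty dp/\Theta(p)<\infty$, there exist $u_0\in X_\Theta$ and two sequences $\nu_k',\nu_k''\to0$ such that the solutions of \eqref{NS} satisfy, for every $T>0$,
$$u^{\nu_k'}\to u_0\quad\text{and}\quad u^{\nu_k''}\to u\quad\text{in }C([0,T];L^2),$$
where $u$ is a weak solution of the Euler equations that does not coincide with $u_0$ on $[0,T]$.

\emph{(ii)} If $\int_0^\infty dp/\Theta(p)=\infty$, then $u^\nu\to u_0$ in $C([0,T];L^2)$ as $\nu\to0$, for every $u_0\in X_\Theta$ and $T>0$.
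\end{theorem}

\begin{remark}
Thus selection can fail if $|\nabla u_0|\lesssim|\log|x||^{1+\epsilon}$ near the origin, and it holds for stationary data with $|\nabla u_0|\lesssim|\log|x||$. Part (ii) is Yudovich's energy argument, and is included only to show that (i) is sharp.
\end{remark}

\begin{remark}
The set of limit points of $u^\nu$ in $C([0,T];L^2)$ is compact and connected (see Section \ref{secNS}), so in (i) it is uncountable. All its elements conserve energy and have vorticity in $L^\infty_tL^p_x$ for every $p<\infty$. Regarded as a flow independent of $x_3$, the example also applies to the 3D equations on $\RR^2\times\mathbb T$.
\end{remark}

\subsection{Ideas of the proof}

Let $W$ be a radial vorticity whose velocity is supported in a thin annulus, and which has an unstable eigenvalue $\lambda$ with angular frequency $m$. For $R>1$ and rapidly decreasing radii $L_j$, the vorticity $\sum_jR^jW(x/L_j)$ is stationary, and its layers do not interact at all. A perturbed layer, however, creates a multipole field. If $\alpha_j$ is the amplitude of the unstable mode of layer $j$, then formally
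$$\dot\alpha_j=R^j\big(\lambda\alpha_j+c\,\kappa_j\alpha_{j+1}\big),\qquad \kappa_j\approx(L_{j+1}/L_j)^{m+2}.$$
This suggests the following plan.
\begin{itemize}
\item When layer $j+1$ reaches a fixed amplitude $\delta$, it has given layer $j$ an amplitude of order $\kappa_j$. Layer $j$ then reaches amplitude $\delta$ after a time of order $R^{-j}\log(1/\kappa_j)$. We make these times summable.
\item To start the cascade, we attach to layer $N$ a \emph{trigger}, made of pairs of tiny vortices with disjoint supports. It is exactly stationary for the Euler equations. For one particular viscosity, the two vortices of each pair diffuse into each other and excite $\alpha_N$.
\item For much smaller viscosities the effect of this trigger is $O(e^{-c/\nu})$, while the amplification by all the layers together is at most $e^{C/\sqrt\nu}$. The trigger is then harmless.
\item We attach triggers to a very sparse set of layers. As $\nu\to0$, the cascade is switched on and off infinitely many times.
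\end{itemize}

There are two main difficulties. First, once a layer leaves the linear regime we know almost nothing about it, and its later motion might cancel the signal that it has already sent. We rule this out by a resonance. If $R$ is close to $1$, consecutive layers have almost the same eigenvalue, and the signal sent during the linear regime has size $\kappa_j\delta/(R-1)$. Everything sent afterwards is bounded by $C\kappa_j$, using only the $L^p$ bounds for the vorticity. Second, viscosity destroys the separation of the supports, and its effect on each layer may be far larger than the signal that we follow. We therefore compare each layer with its evolution under the heat equation, and prove that the vorticity between the layers is negligible.

\subsection{Outline of the paper}
Section 2 fixes the notation and collects some facts about the velocity and the Navier--Stokes equations. In Section 3 we construct the unstable layer and the trigger. In Section 4 we bound the interactions between layers and reduce the problem to a system of differential inequalities. In Section 5 we carry out the induction over the layers and prove Theorem \ref{main}.

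\section{Preliminaries and notation}

\subsection{Basic notation}
We write $x=x_1+ix_2=re^{i\theta}$ and $x^\perp=(-x_2,x_1)$, and $\bar x$ is the complex conjugate. An integer $m\ge201$ will be fixed in Lemma \ref{ring}. We call a function or a vector field \emph{symmetric} if it is invariant under the rotation by $2\pi/m$. We set
$$\An(r_1,r_2)=\{r_1\le r\le r_2\},\qquad \An=\An(0.5,1.5),\qquad \|\cdot\|=\|\cdot\|_{H^3(\An)},$$
and fix a smooth radial cutoff $\chi$, equal to $1$ on $\An(0.7,1.3)$ and supported in $\An(0.6,1.4)$. A quantity is $O(\nu^\infty)$ if it is bounded by $C_k\nu^k$ for every $k$.

A \emph{vortex} is a bounded, compactly supported $H^1$ field of the form $v=\Omega(|x-x_0|)(x-x_0)^\perp$. For such a field $v\cdot\nabla v$ is a gradient, and the same is true for $e^{t\Delta}v$. A sum of vortices with disjoint supports is a stationary Euler flow.

\subsection{Properties of the velocity}
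Let $K[\w]=\frac1{2\pi}\nabla^\perp(\log|\cdot|*\w)$. Splitting the kernel gives
\begin{equation}\label{Kinf}
\|K[\w]\|_{L^\infty}\le C\|\w\|_{L^1}^{1/3}\|\w\|_{L^4}^{2/3}.
\end{equation}
For $|y|<|x|$ we have $\log|x-y|=\log|x|-\Re\sum_{n\ge1}\frac1n(\bar y/\bar x)^n$. Against a symmetric $\w$, only the terms with $m\mid n$ survive (compare \cite{EJ}). Hence, for symmetric $\w$,
\begin{align}
\|K[\w]\|&\le C\Big|\int\w\Big|+C\int|y|^m|\w| &&\text{if }\supp\w\subset\{|y|\le0.4\},\label{Kin}\\
\|K[\w]\|&\le C\int|y|^{-m}|\w| &&\text{if }\supp\w\subset\{|y|\ge2\},\label{Kout}\\
|K[\w](x)|&\le C|x|^{m-1}\int|y|^{-m}|\w| &&\text{if }\supp\w\subset\{|y|\ge2|x|\}.\label{Kcenter}
\end{align}
Outside a centered disc containing $\supp\w$, the part of the radial component of $K[\w]$ with angular frequency $\pm m$ is
\begin{equation}\label{multipole}
\frac1{2\pi}\Re\big(i\mu(\w)r^{-m-1}e^{im\theta}\big),\qquad \mu(\w):=\int\bar y^m\w(y)\,dy.
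\end{equation}

\subsection{The Navier--Stokes equations}\label{secNS}
We use the following classical facts. The solution of \eqref{NS} depends continuously on $(u_0,\nu)\in L^2\times(0,\infty)$ in $C([0,T];L^2)$, and it is symmetric if $u_0$ is. Its vorticity solves
\begin{equation}\label{AD}
\p_tg+u\cdot\nabla g=\nu\Delta g,
\end{equation}
and the $L^p$ norms of solutions of \eqref{AD} do not increase.

If $\w_0\in L^1\cap L^4$, every sequence $\nu\to0$ has a subsequence along which $u^\nu$ converges to a weak solution of the Euler equations \cite{DM}, locally uniformly and in $C([0,T];L^2_{\rm weak})$. The limit is bounded in $H^1\cap L^\infty$, so it conserves energy. The convergence therefore holds in $C([0,T];L^2)$.

Finally, suppose that $\nu\le1$, and that on an open set $\mathcal O$ we have $u_0=0$ and $|u|\le C$ for $0\le t\le T$. Then, at distance at least $1/100$ from the complement of $\mathcal O$,
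\begin{equation}\label{serrin}
|\nabla^ku|\le C_k\nu^{-k}\qquad(0\le t\le T).
\end{equation}
This is Serrin's interior estimate \cite{Serrin}, applied at scale $\nu$ in space and time after extending $u|_{\mathcal O}$ by zero to $t<0$.

To confine the vorticity we use the exponential weights of Davies \cite{Davies}.

\begin{lemma}\label{barrier}
Let $g$ solve \eqref{AD}, with $u$ bounded and divergence free. Let $\phi(x,t)\ge0$ be bounded and Lipschitz, with $|\nabla\phi|\le1$ and $\p_t\phi+u\cdot\nabla\phi\le0$. Then, for $d>0$,
$$\|g(t)\|_{L^2(\{\phi(t)\ge d\})}\le e^{t-d/\sqrt\nu}\|g(0)\|_{L^2}+\|g(0)\|_{L^2(\{\phi(0)>0\})}.$$
\end{lemma}

\begin{proof}
By linearity and the decay of the $L^2$ norm, we may assume that $g(0)=0$ where $\phi(0)>0$. The claim then follows from
$$\frac d{dt}\int g^2e^{2\phi/\sqrt\nu}\le\int\big(-2\nu|\nabla g|^2+4\sqrt\nu|g||\nabla g|\big)e^{2\phi/\sqrt\nu}\le2\int g^2e^{2\phi/\sqrt\nu}.\qedhere$$
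\end{proof}

The next lemma will produce the stationary limit.

\begin{lemma}\label{quiet}
If $u_0$ is a finite sum of vortices with disjoint supports, then $u^\nu\to u_0$ in $C([0,T];L^2)$ as $\nu\to0$, for every $T$.
\end{lemma}

\begin{proof}
Write $u_0=\sum v_i$, $v_i^h=e^{\nu t\Delta}v_i$ and $u^h=\sum v_i^h$. Then $u^h$ solves \eqref{NS} with the force $f=\sum_{i\ne l}v_i^h\cdot\nabla v_l^h$. The supports are at positive distance from each other, so $\|f(t)\|_{L^2}\le Ce^{-c/(\nu t)}$. Since $u_0$ is bounded, $\|\nabla u^h(t)\|_{L^\infty}\le C(\nu t)^{-1/2}$. The energy estimate gives, for $t\le T$,
$$\|u^\nu(t)-u^h(t)\|_{L^2}\le CT\exp\Big(C\sqrt{T/\nu}-\frac c{\nu T}\Big)\to0.$$
Moreover $u^h\to u_0$ in $C([0,T];L^2)$.
\end{proof}

\section{The evolution of a single layer}

For a smooth radial $W$ supported in $\An$, with $K[W]=\Omega(r)x^\perp$, we consider the linearized Euler operator
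$$\Lin w=-\Omega\,\p_\theta w-K[w]\cdot\nabla W$$
on symmetric functions in $L^2(\An)$, extended by zero. As in \cite{Vishik}, the symmetry serves to isolate one unstable mode. Our profile is Rayleigh's triangular jet \cite{Ray}, smoothed and bent into a ring.

\begin{lemma}\label{ring}
There exist $m\ge201$, a smooth radial $W$ such that $W$ and $K[W]$ are supported in $\An(0.99,1.01)$, a number $\lambda$ with $\gamma:=\Re\lambda>0$, a smooth function $\varphi=g_*(r)e^{im\theta}$ supported in $\An(0.99,1.01)$, and a functional $\ell(w)=\int_\An\xi_*(r)e^{-im\theta}w\,dx$ with $\xi_*$ smooth, such that:
\begin{itemize}
\item[(a)] $\Lin\varphi=\lambda\varphi$, $\ell(\Lin w)=\lambda\ell(w)$, and $\ell(\Re(\alpha\varphi))=\alpha$ for all $\alpha\in\mathbb C$.
\item[(b)] If $w$ is real and $\ell(w)=0$, then $\|e^{t\Lin}w\|_{L^2}\le Ce^{\gamma t/8}\|w\|_{L^2}$ for $t\ge0$.
\item[(c)] There are constants $\mu_*,c_*\ne0$ such that $\mu(\Re(\alpha\varphi))=\mu_*\alpha$, and $\ell(-K[\w]\cdot\nabla W)=c_*\mu(\w)$ for every real symmetric $\w$ supported in $\{r\le0.95\}$.
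\end{itemize}
\end{lemma}

\begin{proof}
We use the variable $y=m\log r$. Let $\varrho\ge0$ be smooth, supported in $[-1,1]$, with integral $1$. Set
$$(y_1,y_2,y_3)=(-\tfrac32,0,\tfrac32),\qquad (J_1,J_2,J_3)=(1,-1-e^{-3/m},e^{-3/m}),$$
and define the compactly supported function $W$ by $\p_yW=\sum_iJ_i\,m\varrho(m(y-y_i))$. Since $\sum J_ie^{2y_i/m}=0$, we have $\int W\,dx=0$. So $W$ and $\Omega$ are supported in $|y|\le\frac32+\frac1m$, which lies in $\An(0.99,1.01)$. The function $U=m\Omega$ solves $\p_yU+\frac2mU=W$. Hence $U\to(\frac32-|y|)_+$ uniformly as $m\to\infty$.

The operator $\Lin$ vanishes on radial functions. On functions $g(r)e^{ik\theta}$, with $k=nm$ and $n\ge1$, it acts by
$$\Lin_ng=-ik\Big(\Omega g-\frac{W'}r\psi\Big),\qquad \psi(r)=-\frac1{2k}\int\min\Big(\frac rs,\frac sr\Big)^kg(s)\,s\,ds.$$
The negative modes are obtained by conjugation. Each $\Lin_n$ is a bounded skew-adjoint operator plus a compact one, so its spectrum off the imaginary axis consists of eigenvalues. The corresponding eigenfunctions and generalized eigenfunctions have the form $g=\xi W'/r$ with $\xi$ smooth. On such functions $\Lin_n$ acts as $\xi\mapsto-inM_n\xi$, where
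$$M_n\xi=U\xi+\frac1{2n}\int e^{-n|y-y'|}\xi(y')\,\p_yW(y')\,dy'.$$
We regard $M_n$ as an operator on the fixed space $L^2(\varrho(s)ds;\mathbb C^3)$, by setting $\xi_i(s)=\xi(y_i+s/m)$.

The diagonal blocks of $M_n$ are self-adjoint, and the other blocks have norm at most $Ce^{-n}/n$, uniformly in $m$. So the eigenvalues of $\Lin_n$ have real part at most $Ce^{-n}$.

For fixed $n$, the operator $M_n$ converges in norm as $m\to\infty$. The limit has real spectrum on the functions whose components have mean zero, and on the constant vector $(1,0,-1)$. On the constant vectors $(\xi_1,\xi_2,\xi_1)$ it is given by
$$\frac1n\begin{pmatrix}\frac12(1+e^{-3n})&-e^{-3n/2}\\ e^{-3n/2}&\frac{3n}2-1\end{pmatrix}.$$
The discriminant of this matrix has the sign of $(3-3n+e^{-3n})^2-16e^{-3n}$. It is negative for $n=1$ and positive for $n\ge2$.

We apply perturbation theory to finitely many $n$, and the bound $Ce^{-n}$ to the others. For large $m$, we find that $\Lin_1$ has an algebraically simple eigenvalue $\lambda$ with $\gamma=\Re\lambda>0$, and that all the remaining spectrum of all the $\Lin_n$ lies in $\{\Re z\le\gamma/16\}$. We fix such an $m$.

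Let $g_*$ be the eigenfunction and $\psi_*$ its stream function. Write $\lambda=-imc$ and $\xi=\psi_*/(\Omega-c)$, so that $g_*=\xi W'/r$. By the symmetry of the kernel, $g\mapsto\int\xi g\,r\,dr$ is a left eigenvector of $\Lin_1$ with eigenvalue $\lambda$. It does not vanish on $g_*$, because $\lambda$ is simple. Taking for $\xi_*$ a suitable multiple of $\xi$ gives (a).

For each single $n$, the bound in (b) follows from the location of the spectrum, since $\Lin_n$ is bounded. The compact part of $\Lin_n$ has norm at most $C/n$, so the bound is uniform for large $n$. This proves (b).

By \eqref{multipole}, the identities in (c) hold with constants $\mu_*$ and $c_*$ that are nonzero multiples of $\int g_*r^{1+m}dr$ and $\int g_*r^{1-m}dr$. If one of these integrals were zero, $\psi_*$ would vanish for large $r$ or for small $r$. This is impossible, since $\psi_*$ is a nontrivial solution of the linear equation
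$$\psi''+\frac1r\psi'-\frac{m^2}{r^2}\psi=\frac{W'}{r(\Omega-c)}\psi.\qedhere$$
\end{proof}

These objects are fixed from now on, and constants may depend on them. For real $w$ we write $Pw=\Re(\ell(w)\varphi)$. The next lemma turns (b) into differential inequalities with no loss of derivatives. As in \cite{BGS,Lin}, this is possible because the flow of $K[W]$ does not stretch exponentially.

\begin{lemma}\label{onering}
There is a seminorm $\beta(w)$, equivalent to $\|w-Pw\|$ on real symmetric functions supported in $\supp\chi$, with the following property. Let $w(t)$ be a smooth family of such functions with
$$\p_tw=\Lin w-b\cdot\nabla w+\nu\Delta w+h,$$
where $b$ is symmetric and divergence free on $\An$. Set $\alpha=\ell(w)$, $\beta=\beta(w)$, $n=|\alpha|+\beta$ and $\varepsilon=\nu+\|b\|$. Then, for almost every $t$,
$$|\dot\alpha-\lambda\alpha-\ell(h)|\le C\varepsilon n,\qquad \dot\beta\le\frac\gamma4\beta+C\varepsilon n+C\|h\|.$$
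\end{lemma}

\begin{proof}
Note that $n$ will be equivalent to $\|w\|$. The first inequality follows by applying $\ell$ to the equation. The function $f=w-Pw$ satisfies $\ell(f)=0$ and
$$\p_tf=\Lin f-b\cdot\nabla f+\nu\Delta f+\tilde h,\qquad \|\tilde h\|\le C\|h\|+C\varepsilon\|w\|,$$
because $P$ maps $L^2$ to smooth functions. For a small $\varsigma>0$ we define
$$\mathcal N_0(f)=\sup_{s\ge0}e^{-\gamma s/8}\|e^{s\Lin}f\|_{L^2},\qquad \mathcal N_3(f)^2=\sum_{i+k\le3}\varsigma^{2i}\|\p_r^i\p_\theta^kf\|_{L^2}^2.$$
These are equivalent to $\|f\|_{L^2}$ and to $\|f\|$. By Duhamel's formula,
$$\dot{\mathcal N}_0\le\frac\gamma8\mathcal N_0+C\varepsilon\|w\|+C\|h\|.$$

For $\mathcal N_3$ we use an energy estimate, in which the transport terms contribute only through commutators. The commutator of $\p_r^i\p_\theta^k$ with $\Omega\p_\theta$ contains only the derivatives $\p_r^{i'}\p_\theta^{k+1}$ with $i'<i$. It contributes at most $C\varsigma\mathcal N_3$ to $\dot{\mathcal N}_3$, and we fix $\varsigma$ so that $C\varsigma\le\gamma/16$. The commutator with $b\cdot\nabla$ contributes $C\|b\|\|f\|$. The viscous term contributes to $\frac d{dt}\mathcal N_3^2$ at most
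$$-c\nu\|\nabla f\|_{H^3}^2+C\nu\|f\|_{H^4}\|f\|\le C\nu\|f\|^2.$$
Finally, $\mathcal N_3(K[f]\cdot\nabla W)\le C\|f\|_{H^2}\le\frac\gamma{16}\mathcal N_3+C'\mathcal N_0$ by interpolation. Altogether,
$$\dot{\mathcal N}_3\le\frac\gamma8\mathcal N_3+C'\mathcal N_0+C\varepsilon\|w\|+C\|h\|.$$
We take $\beta(w)=\mathcal N_3(f)+8C'\gamma^{-1}\mathcal N_0(f)$.
\end{proof}

We now introduce the trigger. Fix a smooth radial function $\Psi\ge0$, not identically zero and supported in $\{r\le\frac12\}$. Let $v_*=\nabla^\perp\Psi(x-1)+\nabla^\perp\Psi(x+1)$, where $\pm1$ are the points $(\pm1,0)$.

\begin{definition}
For small $q>0$, let $\rho=q^{1/100}$ and $x_0=(0.9,0)$. Let $v_q$ be the sum of the $m$ rotations, by the multiples of $2\pi/m$, of the field
$$q^{1/2}\rho\,v_*\Big(\frac{x-x_0}\rho\Big).$$
The \emph{trigger} is $Z_q=\curl v_q$, and its \emph{strength} is $\sigma=q\rho^4=q^{1.04}$.
\end{definition}

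The field $K[W]+v_q$ is a sum of $2m+1$ vortices whose supports are at distance at least $\rho$ from each other. Moreover $\|v_q\|_{L^2}^2=C\sigma$.

\begin{lemma}\label{trigger}
There exist $\nu_*>0$ and a function $\Phi$, with $|\Phi(t)|\le Ct$ and $\hat\Phi:=\int_0^\infty e^{-\lambda t}\Phi(t)\,dt\ne0$, such that the following holds for small $q$ and $0\le t\le\log^2\nu$. Given $V$, write $F=\nu\Delta V-\p_tV-K[V]\cdot\nabla V$.
\begin{itemize}
\item[(a)] If $\nu\le q$, and $V=e^{\nu t\Delta}W$ or $V=e^{\nu t\Delta}(W+Z_q)$, then $\|F\|=O(\nu^\infty)$.
\item[(b)] If $\nu=\nu_*\rho^2$, there is a smooth symmetric function $Y$, supported in $\An(0.87,0.93)$, with $Y(0)=0$ and $\int Y=0$, such that $V=e^{\nu t\Delta}(W+Z_q)+Y$ satisfies
$$\|F\|\le C\sigma(1+t)^2,\qquad |\ell(\chi F)-\sigma\Phi(t)|\le Cq^{1/100}\sigma(1+t)^2.$$
Moreover $|\mu(Y)|\le C\sigma t$, and
\begin{equation}\label{KY}
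|\nabla^kK[Y](x)|\le C_k\sigma t\,(1+r)^{-m-1-k}\qquad\text{if }r\le0.85\text{ or }r\ge0.96.
\end{equation}
\end{itemize}
In both cases, $\nu+\|V-W\|_{C^4}+\|K[V-W]\|\le Cq^{1/100}$.
\end{lemma}

\begin{proof}
In case (a), $F$ contains only interactions between different vortices. Their initial supports are at distance at least $\rho\ge\nu^{1/100}$, so the decay of the heat kernel gives $\|F\|=O(\nu^\infty)$.

In case (b), let $v=e^{\nu t\Delta}v_q$, $Z=\curl v$ and $W^h=e^{\nu t\Delta}W$. Let $\chi_1$ be a radial cutoff, equal to $1$ on $\An(0.88,0.92)$ and supported in $\An(0.87,0.93)$. We set
$$S=\int_0^te^{\nu(t-s)\Delta}(v\otimes v)(s)\,ds,\qquad Y=-\curl\dv(\chi_1S).$$
We have $\|\nabla^kv\|_{L^\infty}\le C_kq^{1/2}\rho^{1-k}$, $\|Y\|_{C^k}\le C_kq\rho^{-k}t$ and $\|S\|_{L^1}\le C\sigma t$. The last bound, two integrations by parts and the symmetry give \eqref{KY} and the bound for $\mu(Y)$. The first two bounds, with $\|W^h-W\|_{C^4}+\|K[W^h-W]\|\le C\nu t$, give the last claim of the lemma, and the same argument applies in case (a).

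Outside $\An(0.88,0.92)$ the tensor $S$ and its derivatives are $O(\nu^\infty)$, with Gaussian decay. Hence $(\p_t-\nu\Delta)Y=-v\cdot\nabla Z+O(\nu^\infty)$. The terms $K[W^h]\cdot\nabla(Z+Y)$ and $v\cdot\nabla W^h$ are also $O(\nu^\infty)$. Therefore
$$F=-K[Y]\cdot\nabla W^h-v\cdot\nabla Y-K[Y]\cdot\nabla(Z+Y)+O(\nu^\infty).$$
The second and third terms have norm at most $Cq^{3/2}\rho^{-7}(1+t)^2=Cq^{0.39}\sigma(1+t)^2$. In the first term, $W^h$ is $O(\nu^\infty)$ for $r\le0.96$, and for $r\ge0.96$ we can use \eqref{KY}. This gives
$$\|F+K[Y]\cdot\nabla W\|\le Cq^{1/100}\sigma(1+t)^2.$$
The bound for $\|F\|$ follows. By Lemma \ref{ring}(c), we also get $\ell(\chi F)=c_*\mu(Y)+O(q^{1/100}\sigma(1+t)^2)$.

It remains to compute $\mu(Y)$. Integration by parts gives
$$\int\bar x^m\curl\dv S=im(m-1)\int\bar x^{m-2}(S_{11}-S_{22}-2iS_{12}),$$
and the heat flow preserves integrals against harmonic polynomials. Hence
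$$\mu(Y)=-im(m-1)\int_0^t\!\!\int\bar x^{m-2}(v_1-iv_2)^2\,dx\,ds+O(\nu^\infty).$$
The $m$ pairs of vortices contribute equally, and the products of different pairs are $O(\nu^\infty)$. For the pair at $x_0$ we replace $\bar x^{m-2}$ by $0.9^{m-2}$ and rescale. We obtain $c_*\mu(Y)=\sigma\Phi(t)+O(\rho\sigma(1+t)^2)$, where
$$\Phi(t)=-ic_*m^2(m-1)\,0.9^{m-2}\int_0^t\mathcal G(\nu_*s)\,ds,\qquad \mathcal G(s)=\int\big(e^{s\Delta}(v_{*,1}-iv_{*,2})\big)^2dx.$$
The Fourier transform $\mathcal F\Psi$ is radial, so Plancherel's theorem gives
$$\mathcal G(s)=\frac1{\pi^2}\int(k_1^2-k_2^2)\sin^2(k_1)\,|\mathcal F\Psi(k)|^2e^{-2s|k|^2}dk.$$
This function is bounded. Since $\mathcal F\Psi(0)\neq0$, the product $s^3\mathcal G(s)$ has a positive limit as $s\to\infty$. The Laplace transform of $\mathcal G$ is therefore analytic and not identically zero in the right half-plane. So it is nonzero at $\lambda/\nu_*$ for some $\nu_*>0$, and with this choice $\hat\Phi\ne0$.
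\end{proof}

\section{Bounds for the interaction between layers}

The lemmas of this section share the same setting, which we describe first. Let $1<R\le\frac{11}{10}$ and let $q_*$ be small. We call a sequence $(q_j)_{j\ge0}$ \emph{admissible} if
$$q_*\ge q_0\ge q_1\ge\dots>0,\qquad q_{j-1}\log(1/q_j)\le1\quad(j\ge1).$$
Given such a sequence and a set $\mathcal S$ of positive integers, we set $L_0=1$, $L_{j+1}=q_jL_j$ and
\begin{equation}\label{datum}
\w_0^{\mathcal S}(x)=\sum_{j\ge0}R^jW_j(x/L_j),\qquad W_j=\begin{cases}W+Z_{q_j}&\text{if }j\in\mathcal S,\\ W&\text{if }j\notin\mathcal S.\end{cases}
\end{equation}
We fix $N\in\mathcal S$ and the viscosity that activates the trigger of layer $N$,
\begin{equation}\label{visc}
\nu=\nu_*\,q_N^{1/50}R^NL_N^2.
\end{equation}
In order to work with smooth solutions, we truncate the sum \eqref{datum} at an arbitrary index $N'>N$. Let $u$ be the resulting solution of \eqref{NS}, let $\w$ be its vorticity, and let $\w^h=e^{\nu t\Delta}\w(0)$. We write $\w=\sum_j\w_j$, where $\w_j$ solves \eqref{AD} with the $j$-th term of \eqref{datum} as datum. Partial sums are denoted by $\w_{>j}$, $\w_{\le j}$, and so on. \emph{The constants $C$ do not depend on $R$, $q_*$, $(q_j)$, $\mathcal S$, $N$, $N'$, or the index of the layer.}

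By the \emph{units of layer $j$} we mean that length is measured in multiples of $L_j$ and time in multiples of $R^{-j}$. We keep the same names for the rescaled functions. In these units layer $j$ is initially $W_j$, and the viscosity is $\nu_j=\nu/(R^jL_j^2)$. We define
$$\kappa_j=Rq_j^{m+2},\qquad \kappa_{j,i}=\prod_{l=j}^{i-1}\kappa_l,\qquad \sigma_j=\kappa_j\ \ (j<N),\qquad \sigma_N=q_N^{1.04},$$
with $\kappa_{j,j}=1$. Since $\nu_N=\nu_*q_N^{1/50}$, $\nu_j=Rq_j^2\nu_{j+1}$ and $(q_j)$ is non-increasing, for small $q_*$ we have
\begin{equation}\label{scales}
\nu_N\le q_N^{1/100},\qquad \nu_{j+1}^{201}\le\nu_j\le q_j\nu_{j+1}\ \ (j<N),\qquad \kappa_{j,a}\sigma_a\ge\nu_j^{m+2}\ \ (j\le a\le N).
\end{equation}

For $j\le N$, in the units of layer $j$, let $V_j$ and $F_j$ be the functions of Lemma \ref{trigger} with $V_j(0)=W_j$. We use case (a) if $j<N$ and case (b) if $j=N$. In the same units we define
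\begin{gather*}
w_j=\chi(\w-V_j),\qquad e_j=u-K[V_j]-K[w_j],\\
\alpha_j=\ell(w_j),\qquad \beta_j=\beta(w_j),\qquad n_j=|\alpha_j|+\beta_j,\\
D_j=\int_0^t\sup_{\mathcal C}|u|\,ds,\qquad \mathcal C=\An(0.75,0.85)\cup\An(1.05,1.15).
\end{gather*}
Thus $w_j$ is the perturbation of layer $j$, the field $e_j$ is the velocity induced by the rest of the fluid, and $D_j$ bounds the displacement on both sides of the layer. All the $w_j$ vanish initially.

Finally, we fix an index $0\le a\le N$ and an interval $[t_{a+1},t^*]$ of the original time, where $t_{N+1}=0$. One should think of $a$ as the innermost layer that is still in the linear regime. On this interval we write
$$\tau=R^a(t-t_{a+1}),\qquad s=\sigma_a(1+\tau)^m,$$
and we make two assumptions.
\begin{itemize}
\item[(A1)] For $j\le a$, we have $D_j\le\frac1{20}$ and $R^jt\le\log^2\nu_j$ at $t=t^*$. If $a<N$, the same holds for $j=a+1$ at $t=t_{a+1}$.
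\item[(A2)] We have $\tau\le\log^2q_a$ at $t=t^*$.
\end{itemize}
All the conclusions below hold on $[t_{a+1},t^*]$. We begin by showing that the gaps between the layers remain almost empty.

\begin{lemma}\label{gaps}
Let $r_j=2q_j$ for $j<a$. Let $r_a=Cq_a(1+\tau)$ if $a<N$, and $r_a=q_a^{1/200}$ if $a=N$. For $j\le a$, in the units of layer $j$, the functions $\w$ and $\w^h$ are $O(\nu_j^\infty)$
\begin{itemize}
\item[(a)] in $L^2$ on $\An(r_j,0.75)\cup\An(1.15,0.75/q_{j-1})$, where $0.75/q_{-1}=\infty$;
\item[(b)] in every $C^k$ on $\An(0.3,0.72)\cup\An(1.2,2.5)$. On this set we also have $|\nabla^ku|\le C_k\nu_j^{-k}$.
\end{itemize}
\end{lemma}

\begin{proof}
We treat $\w$. The proof for $\w^h$ is the same, with velocity zero. In the units of layer $j$, the $L^p$ bounds for \eqref{AD} give
\begin{equation}\label{Lp}
\|\w_{\le j}\|_{L^\infty}\le C,\qquad \|\w_{>j}\|_{L^p}\le Cq_j^{2/p}\quad(1\le p\le4).
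\end{equation}
By (A1), we can apply Lemma \ref{barrier} with
$$\phi=\min\{(r-1.05-D_j)_+,\tfrac1{20}\}\qquad\text{and with}\qquad \phi=\min\{(0.85-D_j-r)_+,\tfrac1{20}\}.$$
We obtain
\begin{equation}\label{conf}
\|\w_{\ge j}\|_{L^2(r\ge1.15)}+\|\w_j\|_{L^2(r\le0.75)}=O(\nu_j^\infty).
\end{equation}
For $i<j$, passing from the units of layer $i$ to those of layer $j$ multiplies $L^2$ norms by at most $L_i/L_j\le\nu_i^{-1}$. Summing \eqref{conf} over $i<j$, we see that $\w_{<j}$ is $O(\nu_j^\infty)$ in $L^2(r\le0.75/q_{j-1})$.

To finish (a), we must bound $\w_{>j}$ on $\{r\ge r_j\}$. If $j<a$, this follows from \eqref{conf} for $j+1$ and \eqref{scales}.

Let now $j=a$. We claim that $|u|\le C_0q_a$ on $\{r\le q_a^{1/200}\}$. For $K[\w_{>a}]$ this follows from \eqref{Kinf} and \eqref{Lp}. The part of $\w_{\le a}$ in $\{r\le0.75\}$ is bounded and is $O(\nu_a^\infty)$ in $L^2$, so its velocity is $O(\nu_a^\infty)$. By \eqref{Kcenter}, the rest of $\w_{\le a}$ contributes at most $Cr^{m-1}\le Cq_a$. This proves the claim.

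We can therefore apply Lemma \ref{barrier} to $\w_{>a}$, starting at time $t_{a+1}$, with
$$\phi=\min\{(r-2q_a-C_0q_a\tau)_+,d\},\qquad d=\begin{cases}q_a&\text{if }a<N,\\ \frac12q_a^{1/200}&\text{if }a=N.\end{cases}$$
By (A2), $\nabla\phi$ is supported where the claim holds. In both cases $d/\sqrt{\nu_a}\ge c\nu_a^{-c}$ for a fixed $c>0$. At time $t_{a+1}$, the part of $\w_{>a}$ in $\{r>2q_a\}$ is zero if $a=N$. If $a<N$ it is $O(\nu_a^\infty)$, by \eqref{conf} for $a+1$. This proves (a).

By \eqref{Kinf}, \eqref{Kcenter} and \eqref{Lp}, we have $|u|\le C$ on $\{r\le3\}$. The initial velocity vanishes on $\An(0.2,0.75)\cup\An(1.15,3)$, so \eqref{serrin} applies there. Interpolating with (a) gives (b).
\end{proof}

We can now bound the velocity that each layer receives from the others. For $j\le a$, set
$$B_j=\sum_{j<i\le a}\kappa_{j,i}\,n_i+\sum_{i<j}n_i+\kappa_{j,a}\,s.$$
The three terms come from the inner layers in the linear regime, from the outer layers, and from the layers $i>a$ together with the active trigger.

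\begin{lemma}\label{field}
For $j\le a$ we have $\|e_j\|\le CB_j$. If $a\ge1$, then
\begin{equation}\label{signal}
\big|\ell(-e_{a-1}\cdot\nabla W)-c_*\mu_*\kappa_{a-1}\alpha_a\big|\le C\kappa_{a-1}(\beta_a+s)+C\sum_{i<a-1}n_i.
\end{equation}
If $a=N$, then $\|e_N\|\le Cq_N^{1/100}\sigma_N+C\sum_{i<N}n_i$.
\end{lemma}

\begin{proof}
If $a=N$, let $Y$ be the corrector of Lemma \ref{trigger}(b) for layer $N$. If $a<N$, let $Y=0$. We put $\w'=\w-\w^h-Y$, and work in the units of layer $j$.

The velocities of the other layers vanish initially on $\An(0.2,3)$, and their sum is bounded by $C(1+r)$. So their heat evolution is $O(\nu_j^\infty)$ in every $C^k$ on $\An(0.3,2.5)$. With Lemma \ref{gaps}(b), this shows that
\begin{equation}\label{middle}
\w'-w_j=O(\nu_j^\infty)\quad\text{in every $C^k$ on }\An(0.3,2.5).
\end{equation}
Take radial cutoffs $\zeta_{\rm in}$ and $\zeta_{\rm out}$. The first equals $1$ for $r\le0.3$ and $0$ for $r\ge0.4$. The second equals $0$ for $r\le2$ and $1$ for $r\ge2.5$. Then, in $H^3(\An)$,
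\begin{equation}\label{split}
e_j=K[\zeta_{\rm in}\w']+K[\zeta_{\rm out}\w']+1_{j<N}K[Y]+O(\nu_j^\infty).
\end{equation}
By \eqref{KY} and scaling, the third term has norm at most $C\kappa_{j,a}s$.

The integral $\int\zeta_{\rm in}\w$ vanishes at time $0$. To bound it later, note that it equals $\int\zeta_{\rm in}\w_{>j}+O(\nu_j^\infty)$, by the proof of Lemma \ref{gaps}. By the same proof, we may replace $\zeta_{\rm in}$ here by $1-\zeta_{\rm out}$. The first barrier in that proof, applied to $\w_{>j}$, shows that $\w_{>j}$ is $O(\nu_j^\infty)$ in $L^2(r\ge1.15)$ at all times in $[0,t^*]$. Hence
$$\frac d{dt}\int(1-\zeta_{\rm out})\w_{>j}=-\int\w_{>j}\,(u\cdot\nabla\zeta_{\rm out}+\nu_j\Delta\zeta_{\rm out})=O(\nu_j^\infty),$$
and this integral also vanishes at time $0$. The same argument applies to $\w^h$, and $\int\zeta_{\rm in}Y=0$. So $\int\zeta_{\rm in}\w'=O(\nu_j^\infty)$.

In view of \eqref{Kin} and \eqref{Kout}, it remains to bound
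$$I_j=\int_{|y|\le0.4}|y|^m|\w'|,\qquad I_j'=\int_{|y|\ge2}|y|^{-m}|\w'|.$$
By scaling, Lemma \ref{gaps}(a) and \eqref{middle},
$$I_j\le\kappa_j(I_{j+1}+Cn_{j+1})+O(\nu_j^\infty)\quad(j<a),\qquad I_j'\le I_{j-1}'+Cn_{j-1}+O(\nu_j^\infty)\quad(j\ge1),$$
and $I'_0=O(\nu_0^\infty)$. In the units of layer $a$, the $L^1$ norm of $\w'$ on $\{r\le r_a\}$ is at most $Cq_a^2$. So $I_a\le Cq_a^2r_a^m+O(\nu_a^\infty)$. This is at most $Cs$ if $a<N$, and at most $Cq_N^3$ if $a=N$.

By \eqref{scales}, a term $O(\nu_i^\infty)$ is bounded by $C\nu_i\kappa_{i,a}\sigma_a$, and $\sum_{i\le N}\nu_i\le2q_N^{1/100}$. When we iterate the two recursions, these terms therefore add up to at most $Cq_N^{1/100}\kappa_{j,a}\sigma_a$. This proves both bounds for $\|e_j\|$.

For \eqref{signal}, we take $j=a-1$ in \eqref{split}. By Lemma \ref{ring}(c), the first and third terms contribute exactly $c_*\mu(\zeta_{\rm in}\w'+Y)$. By scaling and the bounds above,
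$$\mu(\zeta_{\rm in}\w'+Y)=\kappa_{a-1}\big(\mu(w_a)+O(s)\big)=\kappa_{a-1}\big(\mu_*\alpha_a+O(\beta_a+s)\big).$$
The remaining terms are bounded by $CI'_{a-1}+O(\nu_{a-1}^\infty)$.
\end{proof}

The next lemma contains everything that we will use about the solution.

\begin{lemma}\label{system}
Let $\varepsilon_j=q_j^{1/100}+n_j+B_j$. For $j\le a$ there are functions $f_j$, with $|f_j|\le CB_j$, such that in the units of layer $j$
\begin{equation}\label{ode}
|\dot\alpha_j-\lambda\alpha_j-f_j|\le C\varepsilon_jn_j,\qquad \dot\beta_j\le\frac\gamma4\beta_j+C\varepsilon_jn_j+CB_j,\qquad \dot D_j\le C(n_j+B_j).
\end{equation}
Moreover,
\begin{align}
|f_{a-1}-c_*\mu_*\kappa_{a-1}\alpha_a|&\le C\kappa_{a-1}(\beta_a+s)+C\sum_{i<a-1}n_i+Cq_*^{1/100}B_{a-1}&&\text{if }a\ge1,\label{fnext}\\
|f_N-\sigma_N\Phi(\tau)|&\le Cq_N^{1/100}s+C\sum_{i<N}n_i&&\text{if }a=N.\label{fN}
\end{align}
\end{lemma}

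\begin{proof}
We subtract the equation for $V_j$ from the vorticity equation and multiply by $\chi$. This gives
$$\p_tw_j=\Lin w_j-b\cdot\nabla w_j+\nu_j\Delta w_j+h_j-\chi K[w_j]\cdot\nabla(V_j-W),$$
where $b=K[V_j-W]+K[w_j]+e_j$ and
\begin{align*}
h_j={}&-e_j\cdot\nabla W-\chi e_j\cdot\nabla(V_j-W)+\chi F_j\\
&+(\w-V_j)(u\cdot\nabla\chi-\nu_j\Delta\chi)-2\nu_j\nabla\chi\cdot\nabla(\w-V_j).
\end{align*}
The second line is $O(\nu_j^\infty)$ in $H^3$, by Lemma \ref{gaps}(b). Lemmas \ref{trigger} and \ref{field}, with \eqref{scales}, give
$$\nu_j+\|b\|\le C\varepsilon_j,\qquad \|h_j\|\le CB_j,\qquad \|\chi K[w_j]\cdot\nabla(V_j-W)\|\le C\varepsilon_jn_j.$$
Lemma \ref{onering} now gives the first two inequalities in \eqref{ode}, with $f_j=\ell(h_j)$. The estimates \eqref{fnext} and \eqref{fN} follow from the formula for $h_j$ and the same two lemmas. On $\mathcal C$, the field $K[V_j]$ is $O(\nu_j^\infty)$, except for the term $K[Y]$ when $j=N$, which is bounded by $Cs$. This gives the bound for $\dot D_j$.
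\end{proof}

\section{Constructing the solutions}

We first show that the trigger of layer $N$ sets off all the outer layers, in times that are bounded independently of $N$.

\begin{theorem}\label{cascade}
There exist $\delta>0$, $R\in(1,\frac{11}{10}]$ and $q_*>0$ with the following property. For every admissible sequence $(q_j)$, every $\mathcal S$ and every $N\in\mathcal S$, consider the solution of \eqref{NS} with initial vorticity \eqref{datum} and viscosity \eqref{visc}. Then for each $j\le N$ there is a time
$$t_j\le C\sum_{i=j}^NR^{-i}\log(1/q_i)$$
at which $|\alpha_j|\ge\delta/2$.
\end{theorem}

\begin{proof}
It is enough to consider the truncated data of Section 4. Indeed, at fixed $\nu$ the solutions converge in $C([0,T];L^2)$ as $N'\to\infty$, and $\alpha_j$ is a continuous function of the velocity in $L^2$.

We will choose, in this order, a large $M\ge1$, a small $\delta\le\frac12$, a small $\eta=R-1$, a large $A$ and a small $q_*$. The constants $C$ and $c$ depend on none of them. We write $o(1)$ for quantities that tend to zero as $q_*\to0$ with $M,\delta,\eta,A$ fixed, uniformly in everything else.

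\medskip
\emph{Step 1: the induction.} We construct the times $t_a$ for $a=N,N-1,\dots,0$, starting from $t_{N+1}=0$. For a given $a$, write $P_j=A^{a-j}\kappa_{j,a}$ for $j\le a$. The induction hypothesis is that, at time $t_{a+1}$,
\begin{equation}\label{hyp}
n_j\le\delta A\sigma_aP_j\quad(j\le a),\qquad\text{and}\qquad |\alpha_a|\ge M\kappa_a\quad\text{if }a<N.
\end{equation}
We also assume, for each earlier stage $i>a$, that
\begin{equation}\label{past}
R^i(t_i-t_{i+1})\le C_1\log(1/q_i),\qquad D_j(t_i)-D_j(t_{i+1})\le C_12^{j-i}\delta\quad(j\le i),
\end{equation}
where $C_1$ is a fixed constant determined below. All of this is trivial for $a=N$.

We use $\tau$ as the time variable. Let $z=\alpha_a|_{\tau=0}$ if $a<N$, and $z=\sigma_N\hat\Phi$ if $a=N$. In both cases $c\sigma_a\le|z|\le CA\sigma_a$. We set $\gamma'=\gamma R^{-1/3}$, $\gamma''=\gamma R^{-2/3}$ and
$$E(\tau)=|z|e^{\gamma\tau},\qquad H(\tau)=2A\sigma_ae^{\gamma'\tau},\qquad G=E+H.$$
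The gaps between the numbers $\gamma/R<\gamma''<\gamma'<\gamma$ are at least $c\eta$. We define $T$ by $E(T)=\delta$, and let $t_a=t_{a+1}+R^{-a}T$. Then
\begin{equation}\label{EH}
0<T\le C\log(1/q_a),\qquad s\le CH,\qquad H\le CAE,\qquad H(T)\le CA\sigma_a^{1-\gamma'/\gamma}=o(1).
\end{equation}
In particular the first part of \eqref{past} holds for $i=a$. By \eqref{scales}, $\sum_{i=j}^N\log(1/q_i)\le C\log(1/\nu_j)$. So (A2) and the bounds on the time in (A1) hold up to $t_a$. We take $2C_1\delta<\frac1{20}$. Then, when $a<N$, \eqref{past} gives the condition on $D_{a+1}$ in (A1).

Consider the largest interval $[0,\tau^*]\subset[0,T]$ on which
\begin{equation}\label{boot}
n_a\le2G,\qquad n_j\le P_jG\quad(j<a),\qquad D_j\le\tfrac1{20}\quad(j\le a).
\end{equation}
These inequalities are strict at $\tau=0$. Lemma \ref{system} applies on $[0,\tau^*]$. We will show that the inequalities remain strict there, so that $\tau^*=T$.

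We may assume that $A\ge2$ and that $A^2\kappa_j\le1$ for all $j$. We have $\kappa_{j,i}P_i=A^{j-i}P_j$ for $i>j$, and $P_{j-1}=A\kappa_{j-1}P_j$. Hence \eqref{boot} gives
\begin{equation}\label{B}
B_j\le\frac CAP_jG\quad(j<a),\qquad B_a=s+\sum_{i<a}n_i\le s+2A\kappa_{a-1}G,
\end{equation}
with the convention $\kappa_{-1}=0$.

\medskip
\emph{Step 2: layer $a$ follows its unstable mode.} By \eqref{EH}, \eqref{boot} and \eqref{B},
$$\varepsilon_an_a+\sum_{i<a}n_i+q_a^{1/100}s\le C\big(q_a^{1/100}+A\kappa_{a-1}+G\big)G\le gE,$$
where $g=CE+CA(q_a^{1/100}+A\kappa_{a-1}+H)$. Admissibility gives $\kappa_{a-1}T=o(1)$, and clearly $q_a^{1/100}T=o(1)$. So, for small $q_*$,
$$\sup_{[0,T]}g+\int_0^Tg\,d\tau\le C\delta.$$
We integrate the equation for $\alpha_a$ in \eqref{ode}. If $a<N$, then $\int_0^\infty e^{-\gamma\tau}s\,d\tau\le C\kappa_a\le C|z|/M$, and we get
$$|\alpha_a-ze^{\lambda\tau}|\le C(M^{-1}+\delta)E.$$
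If $a=N$, we use \eqref{fN} and $|e^{\lambda\tau}\int_\tau^\infty e^{-\lambda\tau'}\Phi(\tau')\,d\tau'|\le C(1+\tau)$, and we get
$$|\alpha_a-ze^{\lambda\tau}|\le C\delta E+Cs.$$
In both cases, the inequality for $\beta_a$ gives $\beta_a\le(\delta A+C)\sigma_ae^{\gamma\tau/4}+C\delta E$. Therefore, for large $A$,
\begin{equation}\label{mode}
|\alpha_a-ze^{\lambda\tau}|+\beta_a\le\vartheta E+H,\qquad \vartheta:=C(M^{-1}+\delta).
\end{equation}
We require $\vartheta\le\frac14$. Then $n_a<2G$.

\medskip
\emph{Step 3: the outer layers remain small.} For $j<a$ we have $\varepsilon_j=o(1)$. By \eqref{ode} and \eqref{B},
$$\frac{dn_j}{d\tau}\le R^{j-a}\big((\gamma+C\varepsilon_j)n_j+CB_j\big)\le\gamma''n_j+\frac CAP_jG.$$
Integrating and using \eqref{hyp}, we find
\begin{equation}\label{outer}
n_j\le P_j\Big(\frac H2+\frac C{\eta A}G\Big)\le P_j\Big(\frac H2+\frac G4\Big)<P_jG,
\end{equation}
provided that $A\ge4C/\eta$.

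For $j\le a$, the increment of $D_j$ on $[0,\tau^*]$ is at most $CP_j\int_0^TG\,d\tau\le C2^{j-a}\delta$. This constant and the first one in \eqref{EH} determine $C_1$. Together with \eqref{past}, we get $D_j\le2C_1\delta<\frac1{20}$.

Hence $\tau^*=T$, and \eqref{past} holds for $i=a$. At $\tau=T$, the estimate \eqref{mode} gives $|\alpha_a|\ge\frac34\delta-o(1)\ge\delta/2$. The estimate \eqref{outer} gives $n_j\le\delta P_j$ for $j<a$, which is the first part of \eqref{hyp} for $a-1$.

\medskip
\emph{Step 4: resonance.} Let $a\ge1$ and $\kappa=\kappa_{a-1}$. It remains to show that $|\alpha_{a-1}|\ge M\kappa$ at $\tau=T$. We have
$$\varepsilon_{a-1}n_{a-1}+\sum_{i<a-1}n_i+q_*^{1/100}B_{a-1}=o(1)\,\kappa G.$$
So \eqref{ode}, \eqref{fnext} and \eqref{mode} give, for small $q_*$,
$$\Big|R\frac{d\alpha_{a-1}}{d\tau}-\lambda\alpha_{a-1}-c_*\mu_*\kappa ze^{\lambda\tau}\Big|\le C\kappa(\vartheta E+H).$$
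The initial value contributes at most $A\kappa H(T)=o(1)\kappa$ to $\alpha_{a-1}(T)$. Moreover,
$$\int_0^Te^{\gamma(T-\tau)/R}(\vartheta E+H)\,d\tau\le\frac C\eta\big(\vartheta\delta+H(T)\big).$$
Duhamel's formula therefore yields
$$\Big|\alpha_{a-1}(T)-\frac{c_*\mu_*\kappa z}{\lambda\eta}\big(e^{\lambda T}-e^{\lambda T/R}\big)\Big|\le\kappa\Big(\frac{C\vartheta\delta}\eta+o(1)\Big).$$
Here $|ze^{\lambda T}|=\delta$, while $|ze^{\lambda T/R}|\le CH(T)=o(1)$. Thus
$$|\alpha_{a-1}(T)|\ge\kappa\Big[\frac\delta\eta\Big(\frac{|c_*\mu_*|}{|\lambda|}-C\vartheta\Big)-o(1)\Big].$$
We choose $M$ and $\delta$ so that $C\vartheta\le|c_*\mu_*|/(2|\lambda|)$, in addition to the earlier conditions $\vartheta\le\frac14$ and $2C_1\delta<\frac1{20}$. Next we choose $\eta\le\frac1{10}$ so small that $\delta|c_*\mu_*|/(2|\lambda|\eta)\ge M+1$. Then we choose $A$ as in Steps 2 and 3, and finally $q_*$. This gives $|\alpha_{a-1}(T)|\ge M\kappa$ and closes the induction.
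\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $\delta$, $R$ and $q_*$ be given by Theorem \ref{cascade}. We start by choosing the scales. Let $p_j=\min\{p\ge0:\Theta(p)\ge R^j\}$. Then
$$\sum_{j\ge0}R^{-j}p_j=\int_0^\infty\sum_{j:\,R^j>\Theta(p)}R^{-j}\,dp\le\frac R{R-1}\int_0^\infty\frac{dp}{\Theta(p)}<\infty.$$
We set $q_j=q\,e^{-j-p_{j+1}}$. Since $p_j=O(R^j)$ and $R<e$, this sequence is admissible for small $q$. Moreover,
$$T_j:=C\sum_{i\ge j}R^{-i}\log(1/q_i)\to0\qquad\text{as }j\to\infty,$$
where $C$ is the constant of Theorem \ref{cascade}.

For any $\mathcal S$, the field $u_0^{\mathcal S}=K[\w_0^{\mathcal S}]$ is a sum of smooth vortices with disjoint supports, which accumulate only at the origin. It is therefore a compactly supported stationary Euler flow, smooth outside the origin. On layer $j\ge1$ we have $|\nabla u_0^{\mathcal S}|\le CR^j$ and $\log(1/|x|)\ge p_j$. Also $\sum_jR^{jp}L_j^2<\infty$ for every $p$, because $L_j\le e^{-j(j-1)/2}$. Hence $u_0^{\mathcal S}\in X_\Theta$. We write $u^{\nu,\mathcal S}$ for the corresponding solution of \eqref{NS}.

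We now choose $\mathcal S=\{N_1<N_2<\dots\}$ and the viscosities $\nu'_k$ by induction, starting with $N_1=1$. Let $\mathcal S_k=\{N_1,\dots,N_k\}$. All the concentric rings together form a single vortex, so $u_0^{\mathcal S_k}$ is a finite sum of vortices with disjoint supports. By Lemma \ref{quiet}, there is $\nu_k'<1/k$ with
$$\sup_{t\le k}\|u^{\nu_k',\mathcal S_k}(t)-u_0^{\mathcal S_k}\|_{L^2}\le1/k.$$
The velocities of the triggers with index at least $N$ have total $L^2$ norm at most $C\sum_{j\ge N}R^jL_j^2$, which tends to zero. By continuous dependence at the fixed viscosity $\nu'_k$, we can choose $N_{k+1}>N_k$ so large that
$$\sup_{t\le k}\|u^{\nu_k',\mathcal S}(t)-u_0^{\mathcal S}\|_{L^2}\le2/k$$
for every $\mathcal S$ with $\mathcal S\cap[1,N_{k+1})=\mathcal S_k$. For the resulting set $\mathcal S$ we put $u_0=u_0^{\mathcal S}$. Then $u^{\nu_k'}\to u_0$ in $C([0,T];L^2)$ for every $T$.

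Let $\nu_k''$ be the viscosity \eqref{visc} with $N=N_k$, so that $\nu_k''\to0$. After passing to a subsequence, $u^{\nu_k''}$ converges in every $C([0,T];L^2)$ to a weak solution $u$ of the Euler equations. Suppose that $u=u_0$ on some interval $[0,T]$, and fix $j$ with $T_j\le T$. As $k\to\infty$, the function $V_j$ converges to $W_j$ uniformly on this interval. In the units of layer $j$, the vorticity of $u_0$ equals $W_j$ on $\An$. Therefore $\alpha_j=\ell(\chi(\w-V_j))$ tends to zero uniformly on $[0,T]$. This contradicts Theorem \ref{cascade}, which gives $\sup_{[0,T_j]}|\alpha_j|\ge\delta/2$ as soon as $N_k\ge j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $v=u^\nu-u_0$ and $X=\|v\|_{L^2}^2+\nu$. The $L^p$ bounds for the vorticity and \eqref{Kinf} show that $\|v\|_{L^\infty}$ and $\|\nabla u^\nu\|_{L^2}$ are bounded uniformly in $\nu$. So the energy estimate gives
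$$\dot X\le2\int|\nabla u_0||v|^2+C\nu.$$
The disc $\{|x|\le X\}$ contributes at most $CX\|\nabla u_0\|_{L^2}$ to the integral. Outside this disc we use the pointwise bound for $\nabla u_0$. Thus
$$\dot X\le CX\,\Theta\big(\log^+(1/X)\big),\qquad X(0)=\nu.$$
Since $\int_0^1\frac{dX}{X\Theta(\log(1/X))}=\int_0^\infty\frac{dp}{\Theta(p)}=\infty$, Osgood's lemma gives $\sup_{[0,T]}X\to0$ as $\nu\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{book} D. Albritton, E. Bru\`e, M. Colombo, C. De Lellis, V. Giri, M. Janisch, H. Kwon. \emph{Instability and non-uniqueness for the 2D Euler equations, after M. Vishik}. Annals of Mathematics Studies 219, 2024.

\bibitem{ACM} D. Albritton, M. Colombo, G. Mescolini. Vanishing viscosity non-unique solutions to the forced 2D Euler equations. Preprint, 2025.

\bibitem{ABC} L. Alp\"oge, T. Buckmaster, M. P. Coiculescu. Extending the C\'ordoba--Mart\'inez-Zoroa IPM blow-up to uniformly space-time smooth forcing. arXiv:2609.16470.

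\bibitem{BGS} C. Bardos, Y. Guo, W. Strauss. Stable and unstable ideal plane flows. \emph{Chinese Ann. Math. Ser. B} 23 (2002).

\bibitem{BTW} C. Bardos, E. S. Titi, E. Wiedemann. The vanishing viscosity as a selection principle for the Euler equations: the case of 3D shear flow. \emph{C. R. Math.} 350 (2012).

\bibitem{BCCDS} E. Bru\`e, M. Colombo, G. Crippa, C. De Lellis, M. Sorella. Onsager critical solutions of the forced Navier--Stokes equations. \emph{Commun. Pure Appl. Anal.} 23 (2024).

\bibitem{BCK} E. Bru\`e, M. Colombo, A. Kumar. Flexibility of two-dimensional Euler flows with integrable vorticity. Preprint, 2024.

\bibitem{BD} E. Bru\`e, C. De Lellis. Anomalous dissipation for the forced 3D Navier--Stokes equations. \emph{Comm. Math. Phys.} 400 (2023).

\bibitem{CFMS} \'A. Castro, D. Faraco, F. Mengual, M. Solera. A proof of Vishik's nonuniqueness theorem for the forced 2D Euler equation. Preprint, 2024.

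\bibitem{Chemin} J.-Y. Chemin. A remark on the inviscid limit for two-dimensional incompressible fluids. \emph{Comm. Partial Differential Equations} 21 (1996).

\bibitem{Ches} A. Cheskidov. Dissipation anomaly and anomalous dissipation in incompressible fluid flows. arXiv:2311.04182.

\bibitem{CDP} A. Cheskidov, M. Dai, S. Palasek. Cascade mechanisms for Navier--Stokes blow-up. arXiv:2609.26790.

\bibitem{CP} M. P. Coiculescu, S. Palasek. Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data. \emph{Invent. Math.} (2025).

\bibitem{CCS} M. Colombo, G. Crippa, M. Sorella. Anomalous dissipation and lack of selection in the Obukhov--Corrsin theory of scalar turbulence. \emph{Ann. PDE} 9 (2023).

\bibitem{CM} D. C\'ordoba, L. Mart\'inez-Zoroa. Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force. arXiv:2309.08495.

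\bibitem{Davies} E. B. Davies. Explicit constants for Gaussian upper bounds on heat kernels. \emph{Amer. J. Math.} 109 (1987).

\bibitem{DM} R. J. DiPerna, A. J. Majda. Concentrations in regularizations for 2-D incompressible flow. \emph{Comm. Pure Appl. Math.} 40 (1987).

\bibitem{EJ} T. M. Elgindi, I.-J. Jeong. Symmetries and critical phenomena in fluids. \emph{Comm. Pure Appl. Math.} 73 (2020).

\bibitem{HT} L. Huysmans, E. S. Titi. Non-uniqueness and inadmissibility of the vanishing viscosity limit of the passive scalar transport equation. Preprint, 2023.

\bibitem{Lin} Z. Lin. Nonlinear instability of ideal plane flows. \emph{Int. Math. Res. Not.} (2004).

\bibitem{Lorenz} E. N. Lorenz. The predictability of a flow which possesses many scales of motion. \emph{Tellus} 21 (1969).

\bibitem{Mail} A. A. Mailybaev. Spontaneous stochasticity of velocity in turbulence models. \emph{Multiscale Model. Simul.} 14 (2016).

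\bibitem{Ray} Lord Rayleigh. \emph{The Theory of Sound}, vol. II, 2nd edition. Macmillan, 1896.

\bibitem{Serrin} J. Serrin. On the interior regularity of weak solutions of the Navier--Stokes equations. \emph{Arch. Rational Mech. Anal.} 9 (1962).

\bibitem{Vishik} M. Vishik. Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II. arXiv:1805.09426, arXiv:1805.09440.

\bibitem{Y1} V. I. Yudovich. Non-stationary flows of an ideal incompressible fluid. \emph{Zh. Vychisl. Mat. Mat. Fiz.} 3 (1963).

\bibitem{Y2} V. I. Yudovich. Uniqueness theorem for the basic nonstationary problem in the dynamics of an ideal incompressible fluid. \emph{Math. Res. Lett.} 2 (1995).

\bibitem{Zheng} F. Zheng. Finite-time blowup of the Euler equation without forcing. arXiv:2610.02509.

\end{thebibliography}

\end{document}
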